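\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\OB}{\mathcal O\mathbb B}
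\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pdR}{\mathrm{pdR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\proet}{\text{\rm pro\'et}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title{A $p$-adic Riemann--Hilbert Correspondence for Holonomic $\cD$-Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic analogue of the theorem of Kashiwara and Mebkhout. On a smooth variety over a $p$-adic field, the solutions of a holonomic $\cD$-module with non-Liouville exponents in Wiersig's overconvergent period structure sheaf form a constructible complex. The solution functor is fully faithful on these modules, even when they are irregular. We describe the image of the regular holonomic complexes intrinsically, which gives an equivalence of categories. Regularity corresponds to convergence on a disc of fixed radius on the Fargues--Fontaine curve.
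\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{Holonomic modules and constructible sheaves}

The complex Riemann--Hilbert correspondence makes three assertions. The solutions of a holonomic $\cD$-module form a constructible complex \cite{Kas75}. The solution functor is fully faithful on regular holonomic complexes, and every constructible complex lies in its image \cite{Del70,Kas84,Meb84}. For irregular modules full faithfulness fails, and D'Agnolo--Kashiwara \cite{DK16} restore it by passing to enhanced ind-sheaves.

Let $X$ be a smooth algebraic variety over a $p$-adic field $k$. In order to obtain a $p$-adic theory, Wiersig \cite{Wie23} introduced overconvergent period sheaves
\[
\BB:=\BB_{\pdR}^{\dag}\subset \OB:=\OB_{\pdR}^{\dag}
\]
on $X^{\an}_{\proet}$ and computed their cohomology. They give a solution functor
\[
\Sol(M):=R\cHom_{\cD_X}(M,\OB)\in D(X^{\an}_{\proet},\BB).
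\]
Building on Scholze \cite{Sch13}, he showed that $\Sol$ sends connections to local systems \cite{Wie26a}. He also proved full faithfulness for versions of $\Sol$ on coadmissible modules over infinite-order operators \cite{Wie25} and on filtered coherent $\cD$-modules \cite{Wie26b}. In the other direction, Liu--Zhu \cite{LZ17} and Diao--Lan--Liu--Zhu \cite{DLLZ23} attach regular connections to de Rham \'etale local systems.

These results leave open what the solutions of a singular holonomic module look like, and which complexes occur. In particular, they do not say how regularity is seen on the side of sheaves; compare the introduction of \cite{Wie26b}. We prove all three assertions of the complex theory for $\Sol$.

\subsubsection{Why the radius matters}

Sections of $\BB$ are built from germs at the point $\infty$ of the Fargues--Fontaine curve. Write $\BB^q:=\BB_{\dR}^{q,+}$ for the sheaf of functions on the disc of radius $p^{-q}$ around $\infty$.

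\begin{example}
On the punctured disc, the equation $xf'=\lambda f$ has the solution $(x/[x^\flat])^\lambda$. The generator $\epsilon$ of $\ZZ_p(1)$ multiplies it by $\exp(-\lambda t)$, where $t=\log[\epsilon]$. This series converges in $\BB^q$ for some $q$ independent of $x$. The irregular equation $x^2f'=-f$ has the solution $\exp(1/x-1/[x^\flat])$, which is multiplied by $\exp((1-[\epsilon]^{-1})/[x^\flat])$. The radius of convergence of this series tends to zero with $|x|$.
\end{example}

We show that this difference characterises regularity. We also show that, under a finiteness condition, convergence on a fixed disc forces an analytic connection to be algebraic.

\subsection{Results}

Fix a Galois-stable $\QQ$-subspace $\Sigma\subset\overline k$ which contains $\QQ$ and consists of non-Liouville numbers, for example $\Sigma=\overline\QQ$. Let $D_\Sigma(X)$ be the category of bounded holonomic complexes with exponents in $\Sigma$ (Definition~\ref{defn:DSigma}), and let $D_{\mathrm{rh},\Sigma}(X)$ consist of the regular ones.

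\subsubsection{Constructibility}

We call a $\BB$-module \emph{lisse} if it comes locally from a de Rham local system over some $\BB^q$. A complex is \emph{constructible} if its cohomology sheaves are lisse along the strata of an algebraic stratification (Definition~\ref{defn:constr}).

\begin{introthm}[Theorem~\ref{thm:sol}]\label{introA}
The functor $\Sol$ is fully faithful on $D_\Sigma(X)$ and takes values in constructible complexes. It commutes with inverse images and tensor products.
\end{introthm}

No regularity is assumed, and the target is the ordinary derived category of sheaves of abstract $\BB$-modules. Thus no Stokes data, topologies or filtrations are needed.

\subsubsection{Regularity and local monodromy}

A lisse sheaf is \emph{uniform} if it comes globally from a de Rham local system over a single $\BB^q$.

\begin{introthm}[Proposition~\ref{prop:reg} and Theorem~\ref{thm:mon}]\label{introB}
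\hfill
\begin{itemize}
\item[(i)] An algebraic connection has regular singularities if and only if its sheaf of solutions is uniform.
\item[(ii)] Let $\LL$ be a uniform sheaf on the punctured disc. Suppose that $H^1(\cEnd\,\LL)$ is finite-dimensional on all small punctured discs. Then near the origin $\LL$ is the sheaf of horizontal sections of $d+A\,dx/x$ for a constant matrix $A$. Its monodromy is $[\epsilon]^A$.
\end{itemize}
\end{introthm}

Part (ii) assumes no meromorphic structure at the origin. The eigenvalues of $A$, modulo $\ZZ$, are the \emph{exponents} of $\LL$.

\subsubsection{The Riemann--Hilbert correspondence}

A lisse sheaf on a variety is \emph{tame} if it is uniform and satisfies the finiteness condition in Theorem~\ref{introB}(ii) on all punctured discs at infinity (Definition~\ref{defn:tame}). Let $D_{\mathrm c,\Sigma}(X,\BB)$ be the category of constructible complexes which are tame, with exponents in $\Sigma$, on all strata.

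\begin{introthm}[Theorem~\ref{thm:RH}]\label{introC}
For every smooth $k$-variety $X$, we have an equivalence
\[
\Sol\colon D_{\mathrm{rh},\Sigma}(X)^{\mathrm{op}}\xrightarrow{\ \simeq\ }D_{\mathrm c,\Sigma}(X,\BB).
\]
\end{introthm}

\begin{remark}
Some condition on the exponents is necessary. Let $M=(\cO,d+\lambda\,dx/x)$ on $\mathbb G_m$, where $\lambda\in\ZZ_p\setminus\ZZ$ and $\liminf|\lambda+n|^{1/n}=0$. The operator $x\partial_x+\lambda$ is surjective on Laurent polynomials, but not on $\cO(\mathbb G_m^{\an})$. By \eqref{eq:coh} below, $\Ext^1(\cO,M)=0$ whereas $\Ext^1(\Sol M,\Sol\cO)\neq0$. We treat algebraic varieties only, and we do not characterise the image of the irregular complexes.
\end{remark}

We outline the proofs and the sources of their ideas. Theorem~\ref{introA} comes from applying Clark's estimate \cite{Cla66} to the equations which define $b$-functions. Over $\mathbb C$, such an argument needs a Fuchsian hypothesis \cite{LM88}. Here it does not, because derivations are bounded operators. For a related use of $b$-functions see Bitoun--Bode \cite{BB21}. For connections, the resulting Corollary~\ref{cor:comp} is the comparison theorem of Andr\'e and Baldassarri \cite{AB01,And04}.

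For Theorem~\ref{introB}, a resolvent estimate for the monodromy operator turns the radius $p^{-q}$ into a lower bound for the radius of convergence of the connection. We reduce to the Robba condition by twisting, in the spirit of Kedlaya \cite{Ked15}. We then combine the finiteness of $H^1$ with the averaging operators from Dwork's proof \cite{Dwo97} of the Christol--Mebkhout theorem \cite{CM97}. To pass to higher dimensions we test convergence at generic points, an idea of Kedlaya \cite{Ked07}.

\subsection{Notation and conventions}

\subsubsection{Ground fields}

The field $k$ is complete and discretely valued of characteristic zero, its residue field is perfect of characteristic $p$, and $|p|=p^{-1}$. An \emph{extension} $K/k$ is an extension of valued fields with the same properties. Let $C$ be the completion of $\overline k$, and let $k_\infty$ be the completed cyclotomic extension of $k$. A number $\lambda\in\overline k$ is \emph{non-Liouville} if $|\lambda-n|^{1/|n|}\to1$ as $n\to\pm\infty$ in $\ZZ$.

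Choose a Galois-invariant $\QQ$-linear retraction $\overline k\to\QQ$, and let $\cR$ be the preimage of $[0,1)$. This is a Galois-stable set of representatives of $\overline k/\ZZ$.

\subsubsection{Miscellany}

Varieties are smooth, separated and of finite type. A \emph{connection} is a vector bundle with integrable connection. A \emph{stratification} is a finite partition into smooth connected locally closed subvarieties, ordered so that the initial unions are open. For $\cD$-modules, $g_+$ is the direct image and $g^*$ is the derived inverse image of the underlying $\cO$-module. For an immersion $\iota\colon S\to X$ of codimension $c$, the algebraic local cohomology is thus $R\Gamma_SM=\iota_+\iota^*M[-c]$. The open disc of radius $\rho\in p^{\QQ}$ is $\DD(\rho)$, the punctured one is $\DD^*(\rho)$, and we omit $\rho$ if it is $1$.

\section{Period sheaves and constructible complexes}

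\subsection{Overconvergent period sheaves}\label{sec:periods}

Let $W$ be a smooth rigid-analytic $k$-variety with projection $\nu\colon W_{\proet}\to W$. Let $V$ be affinoid perfectoid over $k_\infty$, and let $\xi\in\A_{\inf}(k_\infty)$ generate the kernel of Fontaine's map $\vartheta$. For $q\ge2$ put $u:=\xi/p^q$. Then $\BB^q(V)$ is the Banach algebra whose unit ball $\A^q(V)$ is the $p$-adic completion of $\A_{\inf}(V)[u]$. It embeds in its $\xi$-adic completion $\BB_{\dR}^+(V)$.

In $\A^q(V)$, the element $u$ generates $\ker\vartheta$, the element $[p^\flat]/p$ is a unit, and $u\mid t\mid p^{q+1}u$. In particular,
\begin{equation}\label{eq:schwarz}
\|b\|_{\BB^{q+j}}\le p^{-j}\|b\|_{\BB^q}\qquad\text{if }\vartheta(b)=0.
\end{equation}
We write $\BB^\dag:=\varinjlim_q\BB^q$, so that locally $\BB=\BB^\dag[1/t,\log t]$.

We use the following theorems of Wiersig, for the underlying sheaves of abstract modules.
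\begin{itemize}
\item[(P1)] \cite{Wie23} Let $W$ be affinoid with \'etale toric coordinates $T_i$, and let $V$ be affinoid perfectoid over its toric tower over $C$. Then
\[
\OB(V)=\varinjlim_q\BB^q(V)\langle Z_1/p^q,\dots,Z_d/p^q\rangle[1/t,\log t],\qquad Z_i=T_i-[T_i^\flat].
\]
For $q\gg0$, the ring $\cO(W)$ maps continuously to $\BB^q(V)\langle Z/p^q\rangle$, and $\partial/\partial T_i$ acts as $\partial/\partial Z_i$.
\item[(P2)] \cite[Theorem 1.3]{Wie23} We have $R\nu_*\OB=\cO$.
\item[(P3)] \cite{Wie26a} The de Rham complex of $\OB$ resolves $\BB$. For a connection $E$, the sheaf $\LL(E):=(E\otimes\OB)^{\nabla=0}$ is locally free over $\BB$, and $\LL(E)\otimes_\BB\OB=E\otimes\OB$.
\end{itemize}
It follows that
\begin{equation}\label{eq:coh}
R\Gamma(W_{\proet},\LL(E))=R\Gamma_{\dR}(W,E).
\end{equation}
Hence $\LL$ is a fully faithful tensor functor. It commutes with inverse images, and $\Sol(E)=\LL(E^\vee)$. Let $\widehat\MM(E):=(E\otimes\OB_{\dR}^+)^{\nabla=0}$ be Scholze's formal version of $\LL(E)$.

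\begin{notation}\label{not:lift}
Let $W$ be affinoid, with a map $x=(x_1,\dots,x_d)$ to the unit polydisc which is a composite of rational embeddings and finite \'etale maps. Let $V$ be affinoid perfectoid over $W_{k_\infty}$, with chosen roots $x_i^\flat$. The variant of Hensel's lemma in \cite{Wie23} gives, for $q\gg0$, a unique continuous lift $s\colon\cO(W)\to\BB^q(V)$ of the structure map with $s(x_i)=[x_i^\flat]$. There is a universal such $V$, so $q$ and a bound for $\|s\|$ can be chosen independently of $V$.

Put $\theta_i:=x_i\partial/\partial x_i$. If the $x_i$ are invertible on $V$, the Taylor series
\[
\widetilde e:=\sum_{\alpha\in\NN^d}\big([x^\flat]/x-1\big)^\alpha\binom{\theta}{\alpha}e
\]
identifies $E(W)\otimes_s\BB_{\dR}^+(V)$ with $\widehat\MM(E)(V)$, and $E(W)\otimes_s\BB(V)$ with $\LL(E)(V)$.
\end{notation}

\subsection{Lisse sheaves}

\begin{defn}
A \emph{$\BB^q$-local system} on $W$ is a sheaf $\MM$ of $\BB^q$-modules on $W_{\proet}$ which is locally a summand of a finite free module. It is \emph{de Rham} if its completion $\widehat\MM:=\MM\otimes\BB_{\dR}^+$ is $\OB_{\dR}$-admissible in the sense of \cite[\S7]{Sch13}. A $\BB$-module is \emph{uniform} if it is isomorphic to $\MM\otimes_{\BB^q}\BB$ for some $q$ and some de Rham $\MM$. It is \emph{lisse} if it is uniform locally on $W$.
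\end{defn}

By descent of vector bundles \cite[Proposition 19.5.3]{SW20}, the module $\MM(V)$ is finite projective over $\BB^q(V)$, and generates $\MM|_V$, for every affinoid perfectoid $V$. If $\MM$ is de Rham, then $\widehat\MM[1/t]=\widehat\MM(E)[1/t]$ for a connection $E$. By the Beauville--Laszlo theorem, $\MM[1/t]\cap\widehat\MM(E)$ is again a $\BB^q$-local system. It defines the same $\BB$-module as $\MM$. We therefore always assume that
\[
\widehat\MM=\widehat\MM(E).
\]

\begin{notation}\label{not:norm}
Let $N$ be a finite projective $\BB^q(V)$-module with a continuous semilinear action of a profinite group $G$. Write $N$ as a summand of $\BB^q(V)^m$, and let $N^\circ$ be the intersection of the $G$-translates of $N\cap\A^q(V)^m$. It is open by Banach--Steinhaus, and $N^\circ\cap uN=uN^\circ$. We give $N$ the norm with unit ball $N^\circ$, and $N_n:=N/u^{n+1}N$ the quotient norm. Then $G$ acts isometrically, and $u^n\colon N_0\to N_n$ is an isometric embedding.
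\end{notation}

The following lemma is a relative version of a convergence theorem of Gao--Wang \cite{GW26}.

\begin{lem}\label{lem:conv}
If $\widehat\MM=\widehat\MM(E)$, then $\MM\otimes_{\BB^q}\BB\cong\LL(E)$.
\end{lem}

\begin{proof}
We show that $\MM\otimes\BB^\dag$ is the $\BB^\dag$-span of the sections $\widetilde e$ in $\widehat\MM(E)$. We may assume that $W$ has toric coordinates and that $E$ is free. Let $V$ be the toric tower over $k_\infty$, and put $N:=\MM(V)$.

Let $\sigma$ generate a sufficiently small open subgroup of the cyclotomic Galois group, and let $\chi$ be the cyclotomic character. By Tate \cite[\S3.1]{Tat67}, $k_\infty$ is the direct sum of its $\sigma$-invariants and a closed subspace on which all $\chi(\sigma)^n\sigma-1$ have uniformly bounded inverses. Now $N_0$ is the completed tensor product of $k_\infty$ with a Banach space on which $\sigma$ acts trivially. Moreover, $t^n$ identifies the twist $N_0(n)$ with $u^nN_n$, and it rescales the norm up to a factor $p$. Hence $\sigma-1$ has an inverse of norm at most $c|n|^{-1}$ on $u^nN_n$, for all $n\ge1$ and a constant $c\geq1$.

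The section $\widetilde e$ is fixed by $\sigma$. Lift its image in $N_{n-1}$ to $w\in N_n$ with the same norm. Then $\widetilde e-w\in u^nN_n$ and $(\sigma-1)(\widetilde e-w)=-(\sigma-1)w$. It follows that
\[
\|\widetilde e\|_{N_n}\le c|n|^{-1}\|\widetilde e\|_{N_{n-1}}.
\]
As $|n!|\ge p^{-n}$, we can write $\widetilde e=\sum u^nw_n$ with $w_n\in N$ of at most exponential growth. This series converges in $N\otimes\BB^{q'}(V)$ for $q'\gg0$. The $\widetilde e$ generate $N\otimes\BB^\dag(V)$ modulo $\xi$. They therefore generate it, since $\xi$ lies in the Jacobson radical of $\BB^\dag(V)$ by \eqref{eq:schwarz}.
\end{proof}

\begin{lem}\label{lem:log}
Let $W$ be quasi-compact and separated, and let $E$ be a logarithmic connection along a strict normal crossings divisor $D\subset W$. Then $\LL(E)$ is uniform on $W\setminus D$.
\end{lem}

\begin{proof}
Cover $W$ by finitely many charts $(W_a,x_a)$ as in Notation~\ref{not:lift}, such that $E$ is free and $D=\{\prod_ix_{a,i}=0\}$ on $W_a$. Some of the $x_{a,i}$ are units. For $V$ over $W_a\setminus D$ with chosen roots, we obtain the submodule $E(W_a)\otimes_{s_a}\BB^q(V)$ of $\widehat\MM(E)(V)$. We claim that, for one large $q$, it depends neither on $a$ nor on the roots.

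Two choices are related by the Taylor series
\[
\widetilde e^{\,(b)}=\sum_\alpha\big(s_b(x_a)/s_a(x_a)-1\big)^\alpha\,\widetilde{e_\alpha}^{(a)},\qquad e_\alpha:=\binom{\theta_a}{\alpha}e .
\]
The norms of the $e_\alpha\in E(W_a)$ grow at most exponentially, because $E$ is logarithmic. On each member of a finite cover of $W_a\cap W_b$, we have $x_{a,i}=wx_b^n$ with $w$ a unit. Hence $s_b(x_{a,i})/s_a(x_{a,i})=s_b(w)/[w^\flat]$. This element is congruent to $1$ modulo $\xi$, and its norm is bounded independently of $V$. By \eqref{eq:schwarz}, the series converges at a level $q$ independent of $V$. This proves one inclusion, and the claim follows by symmetry.

The submodules glue to a $\BB^q$-local system with completion $\widehat\MM(E)$. Now apply Lemma~\ref{lem:conv}.
\end{proof}

\begin{cor}\label{cor:lisse}
The functor $\LL$ is an equivalence between connections and lisse sheaves on $W$.
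\end{cor}

\begin{proof}
Combine \eqref{eq:coh}, Lemma~\ref{lem:conv}, and Lemma~\ref{lem:log} for $D=\emptyset$.
\end{proof}

\subsection{Constructible complexes}

Let $\iota\colon S\to X$ be a locally closed subset of a variety. For a $\BB$-module $G$ on $X^{\an}_{\proet}$, put $G_S:=G\otimes_\ZZ\ZZ_{S^{\an}}$. This is the sheaf-theoretic restriction to $S$, extended by zero.

Suppose that $S$ is defined by $f_1=\dots=f_l=0$. Let $V\in X^{\an}_{\proet}$ be quasi-compact and quasi-separated, and put $V_m:=\{|f_i|\le|p|^m\text{ for all }i\}\subset V$. Then
\begin{equation}\label{eq:germ}
G_S(V)=\varinjlim_mG(V_m).
\end{equation}
Indeed, the right-hand side is a sheaf on such $V$. It is a quotient of $G$, and the kernel consists of the sections which vanish near $S$.

\begin{defn}\label{defn:constr}
Let $S$ be smooth. A $\BB$-module $G=G_S$ is \emph{lisse along $S$} if every point of $S^{\an}$ has an \'etale neighbourhood in $X^{\an}$ on which $G\cong\LL_S$ for a lisse sheaf $\LL$. A bounded complex $F$ of $\BB$-modules is \emph{constructible} if there is a stratification such that $\cH^i(F)_S$ is lisse along $S$, for all $i$ and all strata $S$.
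\end{defn}

If $G$ is lisse along $S$, then its inverse image $\iota^*G$ under the morphism of ringed sites is a lisse sheaf on $S^{\an}$.

\begin{lem}\label{lem:strata}
The functor $\iota^*$ is fully faithful on sheaves which are lisse along $S$.
\end{lem}

\begin{proof}
We may assume that $S$ is closed, and work \'etale locally. By Kiehl's tubular neighbourhood theorem \cite[Theorem 1.18]{Kie67}, we are reduced to $\LL(E)_S$ and $\LL(E')_S$, where $S$ is affinoid and $E,E'$ are connections on the product of $S$ with a polydisc. By \eqref{eq:germ} and \eqref{eq:coh}, a morphism between them is a germ along $S$ of a horizontal map $E\to E'$. Every horizontal map on $S$ extends uniquely to such a germ, since its Taylor series converges on a smaller polydisc.
\end{proof}

\section{Solutions of holonomic complexes}

\subsection{Main result}

\begin{defn}\label{defn:DSigma}
A connection on a variety has \emph{exponents in $\Sigma$} if, after pullback to any smooth $\overline k$-curve, the exponents in its Turrittin--Levelt decomposition at each point at infinity lie in $\Sigma$. A bounded holonomic complex $M$ lies in $D_\Sigma(X)$ if there is a stratification such that, on each stratum $\iota\colon S\to X$, all $\cH^i(\iota^*M)$ are connections with exponents in $\Sigma$.
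\end{defn}

Refining stratifications shows that $D_\Sigma$ is triangulated. It also shows that $D_\Sigma$ is stable under inverse images, tensor products, and direct images along immersions. Every object is an iterated extension of shifts of complexes $\iota_+E$, where $E$ is a connection with exponents in $\Sigma$ on a stratum.

\begin{thm}\label{thm:sol}
Let $M,N\in D_\Sigma(X)$, and let $g\colon X'\to X$ be a morphism of varieties.
\begin{itemize}
\item[(i)] The complex $\Sol(M)$ is constructible.
\item[(ii)] The maps $Lg^*\Sol(M)\to\Sol(g^*M)$ and $\Sol(M)\otimes^L_\BB\Sol(N)\to\Sol(M\otimes^L_\cO N)$ are isomorphisms.
\item[(iii)] The map $\RHom_{\cD_X}(N,M)\to\RHom_\BB(\Sol M,\Sol N)$ is an isomorphism.
\end{itemize}
\end{thm}

The proof is completed in \S\ref{sec:proofsol}. Its main step shows that $\Sol$ turns meromorphic extension into extension by zero.

\subsection{Roots of $b$-functions}

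Let $Y$ be an affine variety, let $f\in\cO(Y)$, and let $i_f\colon Y\to Y\times\A^1$ be the graph of $f$. Write $z$ for the coordinate on $\A^1$, and put $\theta:=z\partial_z$. Let $D':=\cD(Y\times\A^1)$, and let $V_0\subset D'$ be the subring generated by $\cD(Y)$, $z$ and $\theta$. A \emph{$\Sigma$-operator} is an element
\[
Q=b(\theta)+zP,\qquad P\in V_0,
\]
where $b$ is a nonzero polynomial with roots in $\Sigma$. A finitely generated $D'$-module is \emph{$\Sigma$-specialisable} if each of its elements is killed by a $\Sigma$-operator.

We use the following standard properties of the $V$-filtration \cite{MS89}. The condition can be checked on generators. It is stable under subquotients, extensions, and proper direct images over $\A^1$. By faithful flatness, it can be checked over $\overline k$ and over the completed local rings of $Y$.

\begin{lem}\label{lem:b}
For $M\in D_\Sigma(Y)$, the cohomology modules of $i_{f+}M$ are $\Sigma$-specialisable.
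\end{lem}

\begin{proof}
We may work over $\overline k$ and assume that $M=\iota_+E$, with $f$ either zero or invertible on the stratum $S$. In the first case every element is killed by some $\partial_z^nz^n=(\theta+1)\cdots(\theta+n)$.

In the second case we use the theorem of Kedlaya and Mochizuki \cite{Ked21,Moc11}. It provides a variety $\widetilde Y$, proper over $Y$, in which $S$ is the complement of a normal crossings divisor and $E$ has a good formal structure at every closed point. This implies the following. After extracting roots of the boundary coordinates $x_1,\dots,x_m$ and passing to the completed local ring $R$, the connection $E$ is an iterated extension of modules
\[
R[1/x_1\cdots x_m]\,e^\phi x^\lambda .
\]
Here either $\phi=wx^{-n}$ with $w\in R^\times$ and $0\ne n\in\NN^m$, or $\phi=0$, in which case we put $n=0$. Restricting to curves through the point shows that $\sum l_i\lambda_i\in\Sigma$ for all positive integers $l_i$. Hence all $\lambda_i$ lie in $\Sigma$.

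A connection is a summand of the direct image of its pullback to a finite cover. By the properties listed above, it therefore suffices to treat these rank one modules. Write $f=vx^a$ with $v\in R^\times$. The direct image under $i_f$ is generated by elements $g=e^\phi x^\lambda f^s$, with $\lambda$ varying by integers. Here $s=-\theta-1$ and $zg=fg$. We must find $b$ with roots in $\Sigma$ such that $b(s)g\in\cD[s]fg$.

Suppose that $n_i>0$. Then $x_i\partial_i(x^ng)=w'g+hx^ng$, where $h\in R[s]$ and $w'=x^nx_i\partial_i\phi$ is a unit. Hence $g\in\cD[s]x^ng$. This holds for every $\lambda$, so $\cD[s]g$ does not change when $g$ is multiplied or divided by a coordinate $x_i$ with $n_i>0$.

Suppose that $n_i=0$ and $a_i>0$. Then
\[
\partial_i(x_ig)=(a_is+\lambda_i+1)g+(\partial_i\phi+s\,\partial_iv/v)\,x_ig .
\]
Since $\partial_i\phi\in x^{-n}R$, the previous paragraph gives $(a_is+\lambda_i+1)g\in\cD[s]x_ig$. Iterating over the factors of $f$, we obtain a polynomial $b$ whose roots have the form $-(\lambda_i+j)/a_i$ with $j\in\ZZ$.
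\end{proof}

\subsection{Two vanishing results}

Let $\Lambda$ be a $k$-Banach space on which $\cD(Y)$ acts by bounded operators. Let $\Lambda\{z\}\subset\Lambda[[z]]$ be the series with positive radius of convergence. Consider the $D'$-modules
\[
\cF_0(\Lambda):=\Lambda[[z]]/\Lambda\{z\},\qquad
\cF_\infty(\Lambda):=\Big\{\sum_{n\ll\infty}u_nz^n:\lim_{n\to\infty}\|u_{-n}\|^{1/n}=0\Big\}\Big/\Lambda[z^{\pm1}].
\]

\begin{lem}\label{lem:clark}
Let $\cF$ be one of these modules, and let $M\in D_\Sigma(Y)$. Then $\RHom_{D'}(i_{f+}M,\cF)=0$.
\end{lem}

\begin{proof}
We first show that every $\Sigma$-operator $Q$ is bijective on $\cF$. On coefficients we have
\[
(Qu)_n=b(n)u_n+\sum_{j=1}^JP_{j,n}u_{n-j},
\]
with operators $P_{j,n}$ which are bounded uniformly in $n$. Choose $n_0$ such that $b(\pm n)\ne0$ for $n\ge n_0$. For $N\geq n_0$, let $I_N$ be the set of integers $\pm n$ with $n_0\le n\le N$. Given a root $\lambda$ of $b$, let $n^*\in I_N$ be closest to $\lambda$. Then $|n-\lambda|\ge|n-n^*|$ for all $n\in I_N$, so
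\[
\prod_{n\in I_N}\min(1,|n-\lambda|)\ge\min(1,|n^*-\lambda|)\,|(2N)!|^2 .
\]
As $\lambda$ is non-Liouville, $\prod_{n\in I_N}\max(1,|b(n)|^{-1})$ grows at most exponentially in $N$.

The operator $Q$ is triangular, hence bijective, on $z^{n_0}\Lambda[[z]]$. If $Qu=g$, the recursion gives $\|u_n\|\le c^n\max_{m\le n}\|g_m\|$ for a constant $c$. Thus $Q$ is also bijective on $z^{n_0}\Lambda\{z\}$, and hence on $\cF_0(\Lambda)$.

Likewise, $Q$ is bijective on $\Lambda[z^{\pm1}]/z^{1-n_0}\Lambda[z]$. The preimage of $gz^{-n}$ has a pole of order at most $n$ and coefficients of norm at most $c^n\|g\|$. So $Q^{-1}$ extends by continuity to the Fr\'echet space of series $\sum_{n\geq n_0}u_{-n}z^{-n}$ with $\|u_{-n}\|^{1/n}\to0$. Thus $Q$ is bijective on $\cF_\infty(\Lambda)$.

We have shown that $\RHom(D'/D'Q,\cF)=0$. Every $\Sigma$-specialisable module $N$ is a quotient of a finite sum of modules $D'/D'Q$, and the kernel $N'$ is again $\Sigma$-specialisable. Therefore $\Ext^i(N,\cF)\cong\Ext^{i-1}(N',\cF)$, and these groups vanish by induction on $i$. Now apply Lemma~\ref{lem:b}.
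\end{proof}

For every $D'$-module $\cF$, adjunction gives
\begin{equation}\label{eq:adj}
\RHom_{D'}(i_{f+}M,\cF)=\RHom_{\cD(Y)}\big(M,[\cF\xrightarrow{z-f}\cF]\big).
\end{equation}
On the right-hand side a vector field $\partial$ acts as $\partial+\partial(f)\partial_z$.

\begin{prop}\label{prop:zero}
Let $j\colon U\to X$ be an open immersion and $M\in D_\Sigma(U)$. Then $\Sol(j_+M)=j_!\Sol(M)$.
\end{prop}

\begin{proof}
We must show that $\Sol(j_+M)$ vanishes along $X\setminus U$. We may assume that $X=Y$ is affine. The \v Cech complex of a cover of $U$ by principal open sets reduces us to the following claim: if $f$ is invertible on $M\in D_\Sigma(Y)$ and $S=\{f=0\}$, then $\Sol(M)_S=0$.

Since $M$ is perfect, it suffices to prove that $\RHom_{\cD(Y)}(M,\OB_S(V))=0$ for $V$ as in (P1). By (P1) and \eqref{eq:germ}, $\OB_S(V)$ is the filtered colimit of the Banach $\cD(Y)$-modules
\[
\Lambda_{m,q,h}:=\bigoplus_{i\le h}t^{-h}(\log t)^i\,\BB^q(V_m)\langle Z/p^q\rangle .
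\]
On $V_m$ we have $f\in p^m\widehat\cO^+$. So we can write $f=p^ma+\xi b_0+\sum Z_ib_i$ with $a\in\A_{\inf}(V_m)$. It follows that $f$ has norm at most $p^{-m}$ on $\Lambda_{m,q,h}$ for $q\gg0$.

Put $\cF:=\varinjlim\Lambda_{m,q,h}\{z\}$. As the norm of $f$ becomes arbitrarily small, division by $z-f$ gives an exact sequence
\[
0\to\cF\xrightarrow{z-f}\cF\xrightarrow{z\mapsto f}\OB_S(V)\to0 .
\]
By \eqref{eq:adj} and perfectness, it remains to show that $\RHom_{D'}(i_{f+}M,\Lambda\{z\})=0$ for each $\Lambda=\Lambda_{m,q,h}$. By Lemma~\ref{lem:clark}, we may replace $\Lambda\{z\}$ with $\Lambda[[z]]=\RHom_{\cD(Y)}(D'/zD',\Lambda)$. The complex then becomes
\[
\RHom_{\cD(Y)}\big([i_{f+}M\xrightarrow{z}i_{f+}M],\Lambda\big),
\]
which vanishes because $z$ is invertible on $i_{f+}M$.
\end{proof}

\begin{cor}\label{cor:comp}
For $M\in D_\Sigma(X)$, we have $\RHom_{\cD_X}(M,\cO_X)=R\Gamma(X^{\an}_{\proet},\Sol M)$.
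\end{cor}

\begin{proof}
Choose a smooth compactification $j\colon X\to\overline X$ whose boundary is a divisor $D$. By (P2), the right-hand side is the cohomology of $R\cHom_\cD(j_+M,j_*\cO_{X^{\an}})$ on $\overline X^{\an}$. By GAGA, applied to a resolution of $j_+M$ by modules induced from vector bundles, the left-hand side is the cohomology of $R\cHom_\cD(j_+M,\cO_{\overline X^{\an}}(*D))$.

Let $Y\subset\overline X$ be affine with $D\cap Y=\{f=0\}$, and let $W\subset Y^{\an}$ be an affinoid subdomain. Let $\Delta$ be a closed disc around $0$ which contains $f(W)$. Then
\[
\cF_\infty(\cO(W))=\cO\big(W\times(\Delta\setminus0)\big)\big/\cO(W\times\Delta)[1/z].
\]
On this module $z-f$ is injective, with cokernel $\cO(W\setminus D)/\cO(W)[1/f]$. By Lemma~\ref{lem:clark} and \eqref{eq:adj}, the two complexes of sheaves are therefore isomorphic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sol}}\label{sec:proofsol}

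Let $\iota\colon S\to X$ be a smooth subvariety of codimension $c$. Proposition~\ref{prop:zero} and the localisation triangles give
\begin{equation}\label{eq:restr}
\Sol(M)_S=\Sol(R\Gamma_SM)=\Sol(\iota_+\iota^*M[-c]).
\end{equation}
Near each point of $S$ there is an \'etale neighbourhood in $X$ which retracts onto the preimage of $S$. There a connection $E\in D_\Sigma(S)$ extends to a connection $E'$ with exponents in $\Sigma$, and
\begin{equation}\label{eq:retr}
\iota_+E[-c]\cong R\Gamma_SE'.
\end{equation}
By \eqref{eq:restr}, $\Sol(\iota_+E[-c])$ is thus locally isomorphic to $\Sol(E')_S$. So it is a sheaf in degree zero, lisse along $S$. For a stratification as in Definition~\ref{defn:DSigma}, we deduce
\begin{equation}\label{eq:strat}
\cH^i(\Sol M)_S=\Sol\big(\iota_+\cH^{-i}(\iota^*M)[-c]\big).
\end{equation}
This proves (i).

We regard (ii) and (iii) as properties of $M$, required for all $N$ and $g$ over all \'etale $X$-schemes. These properties are \'etale local and stable under shifts and cones. They are also stable under $j_+$ for open immersions $j$, by Proposition~\ref{prop:zero}. Indeed, in (ii) both sides are then extensions by zero, and in (iii) both sides can be computed on the open subset by adjunction.

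By \eqref{eq:retr} and the localisation triangle, it therefore suffices to treat a connection $M=E$. In this case (ii) follows from (P3). For (iii), we have
\[
\RHom_{\cD_X}(N\otimes E^\vee,\cO_X)
\overset{\ref{cor:comp}}{=}R\Gamma\big(X^{\an}_{\proet},\Sol(N\otimes E^\vee)\big)
=\RHom_\BB(\Sol E,\Sol N).
\]
This completes the proof.\qed

\section{Local monodromy}\label{sec:local}

\subsection{Main result}

Write $\theta:=x\partial_x$, and write $x^\mu$ for the connection $d+\mu\,dx/x$. A connection on a punctured disc is \emph{Fuchsian} if it has a basis on which $\theta$ acts by a constant matrix $A$. Its \emph{exponents} are the eigenvalues of $A$, taken modulo $\ZZ$. Multiplying basis vectors by powers of $x$, we may prescribe their representatives.

\begin{thm}\label{thm:mon}
Let $E$ be a connection on $\DD^*$ such that $\LL(E)$ is uniform. Suppose that the space $H^1(\DD^*(\rho)_{\proet},\cEnd\,\LL(E))$ is finite-dimensional over $k$ for all small $\rho$. Then $E$ is Fuchsian on some $\DD^*(\rho)$.
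\end{thm}

We prove Theorem~\ref{thm:mon} in \S\ref{sec:proofmon}. Let $\Omega$ be a maximal immediate extension of $C$. It is algebraically closed and spherically complete, with value group $p^\QQ$. Let $F_\rho$ be the completion of $\Omega(x)$ for the Gauss norm of radius $\rho$, and put $\omega:=p^{-1/(p-1)}$.

A connection $E$ of rank $r$ on a punctured disc over $\Omega$ has intrinsic subsidiary radii $R_1(\rho)\le\dots\le R_r(\rho)\le1$. It is \emph{Robba} if they are all equal to $1$. We use the following facts from \cite{Ked10}.
\begin{itemize}
\item[(D1)] (\S6.5) Let $P(\theta)$ be the monic operator which kills a cyclic vector of $E\otimes F_\rho$. The numbers $\omega/R_i(\rho)$ which exceed $1$ are the absolute values exceeding $1$ of the roots of $P$. In particular, $\max(1,|\theta|_{\mathrm{sp}})=\max(1,\omega/R_1)$.
\item[(D2)] (Theorem 11.3.2) Each function $-\log(R_1\cdots R_i)$ is continuous, convex and piecewise affine in $-\log\rho$, with slopes in $\frac1{r!}\ZZ$.
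\item[(D3)] (Theorem 12.4.2) If all $R_i$ are constant, then $E$ is a direct sum of connections which each have a single radius.
\item[(D4)] (Theorem 10.5.1) The direct image along $x\mapsto x^p$ changes the largest radius $R$ to $\psi(R):=\max(R^p,R/p)$.
\item[(D5)] (Dwork--Robba, \S18.2) If $E$ is Robba, then $\binom\theta j$ has norm $O(j^{r-1})$ on each closed annulus.
\item[(D6)] (Clark, \S13.2) Consider a logarithmic connection on a disc whose residue has eigenvalues in $\Sigma$, no two of which differ by a nonzero integer. Near $0$ it has a holomorphic basis on which $\theta$ acts by a constant matrix.
\end{itemize}

\subsection{A bound on the radius of convergence}

\begin{prop}\label{prop:bound}
Let $\MM$ be a $\BB^q$-local system of rank $r$ on $\DD^*$ with $\widehat\MM=\widehat\MM(E)$. Then $R_1(\rho)\ge p^{-q-2r-1}$ for all $\rho$.
\end{prop}

\begin{proof}
By continuity we may assume $\rho\in p^\QQ$. After a finite extension of $k$ and a rescaling, we work on the circle $|x|=1$, where $E$ is free. By (D1), it suffices to prove $|\theta|_{\mathrm{sp}}\le p^{q+2r}$.

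Let $V$ be the perfectoid circle over $C$, and let $L$ be its completed residue field at the Gauss point. Let $\gamma$ be the generator of $\ZZ_p(1)$ with $\gamma[x^\flat]=[\epsilon][x^\flat]$, and put $\tau:=\gamma-1$. Apply Notation~\ref{not:norm} to $N:=\MM(V)\otimes\BB^q(L)$. For a section $e$ of $E$, we have $\gamma\widetilde e=\sum_jt^j\,\widetilde{\theta^je}/j!$. Hence
\begin{equation}\label{eq:tau}
\tau^n\widetilde e=t^n\,\widetilde{\theta^ne}\quad\text{and}\quad\tau^{n+1}\widetilde e=0\qquad\text{in }N_n .
\end{equation}

Let $y$ be a variable. For a Banach space $B$, let $B^{(y)}$ be the Banach space of Laurent series with coefficients in $B$ which converge on the circle $|y|=p^{-2}$. The field $L$ is the completed orthogonal sum of the spaces $L^\gamma x^a$ for $a\in\ZZ[1/p]/\ZZ$. The operator $\tau$ vanishes on the summand with $a=0$. On each other summand it is a scalar $\zeta-1$ of absolute value at least $p^{-1}$. So $y-\tau$ has an inverse of norm at most $p^2$ on $L^{(y)}$. This inverse raises the order of a pole at $y=0$ by at most one.

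The $u$-adic filtration and a flag of $E$ give a $\gamma$-stable filtration of $N_n$ with $r(n+1)$ graded pieces. Each piece is a copy of $L$ whose unit ball is a fractional ideal. As $\|y-\tau\|\le1$, it follows by induction that $y-\tau$ has an inverse of norm at most $p^{2r(n+1)}$ on $N_n^{(y)}$. Using only the $u$-adic filtration, whose graded pieces are $E\otimes L$, we also see that $(y-\tau)^{-1}w'$ has a pole of order at most $n$ for every $w'\in uN_n$.

Fix a lift $w\in N$ of $e\in N_0$. Then $w-\widetilde e\in uN_n$. By \eqref{eq:tau}, the coefficient of $y^{-n-1}$ in $(y-\tau)^{-1}w$ is therefore $t^n\,\widetilde{\theta^ne}$. This gives
\[
p^{2(n+1)}\,\|t^n\,\widetilde{\theta^ne}\|_{N_n}\le p^{2r(n+1)}\|w\| .
\]
Since $t$ divides $p^{q+1}u$ and $u^n$ is an isometry, we find $\|\theta^ne\|_{N_0}=O(p^{(q+2r)n})$. Apply this to a basis of $E$ and use the Leibniz rule.
\end{proof}

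\subsection{Reduction to the Robba condition}

\begin{lem}\label{lem:twist}
Let $E$ have rank $r$ on $\DD^*$ over $\Omega$, with $R_1\ge1/c$ everywhere. Put $\rho_0:=c^{-r\cdot r!}$. On $\DD^*(\rho_0)$, the connection $E$ is a direct sum of connections $x^\mu\otimes E_\mu$, with $\mu\in\Omega$ and $E_\mu$ Robba.
\end{lem}

\begin{proof}
The functions in (D2) are convex with values in $[0,r\log c]$, so they are non-increasing. Their nonzero slopes are at most $-1/r!$. Hence all $R_i$ are constant for $\rho<\rho_0$.

The radius $R(x^\mu)$ is the radius of convergence of $(1+z)^\mu$, capped at $1$. It is a continuous and strictly decreasing function of the distance from $\mu$ to $\ZZ_p$. If $R(x^\mu)<1/c$, then all radii of $E\otimes x^\mu$ equal $R(x^\mu)$. Otherwise they are all at least $1/c$. In both cases they are constant for $\rho<\rho_0$. By continuity, the same holds for every direct summand of $E$ on $\DD^*(\rho_0)$.

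We may thus replace $E$ with an indecomposable summand. By (D3), each $E\otimes x^\mu$ has a single radius $g(\mu)$. For $\delta<\sup g$, the set $\{g\ge\delta\}$ is a coset of the group $\{\mu:R(x^\mu)\ge\delta\}$, so it is a finite union of closed discs. As $\Omega$ is spherically complete, $g$ attains its supremum. After twisting, it does so at $\mu=0$.

Suppose that $g(0)<1$. Choose $n$ with $R:=\psi^n(g(0))<\omega$, and let $E'$ be the direct image of $E$ along $x\mapsto x^{p^n}$. By (D4), the largest radius of $E'\otimes x^\mu$ is $\psi^n(g(p^n\mu))\le R$, with equality for $\mu=0$. Applying (D1) at a radius in $p^\QQ$ shows that $\omega/R\in p^\QQ$.

Now apply (D1) to $E'$ at a radius $\rho\notin p^\QQ$. The polynomial $P$ has a root $\alpha$ with $|\alpha|=\omega/R\in|\Omega^\times|$. The algebraic closure of $F_\rho$ has the same residue field as $\Omega$, so $|\alpha+\mu|<|\alpha|$ for some $\mu\in\Omega$. The polynomial of $E'\otimes x^\mu$ is $P(\theta-\mu)$, which has the root $\alpha+\mu$. By (D1), this twist has a radius larger than $R$. This contradiction shows that $g(0)=1$.
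\end{proof}

\subsection{Connections satisfying the Robba condition}

Let $E$ be Robba of rank $r$ on $\DD^*(\rho)$ over $\Omega$. For a locally analytic function $h=\sum a_j\binom zj$ on $\ZZ_p$, put $h(\theta):=\sum a_j\binom\theta j$.

Suppose that $h$ is analytic of norm at most $1$ on each coset of $p^n\ZZ_p$. Amice's theorem gives $|a_j|\le|\lfloor j/p^n\rfloor!|$. By (D5), on each closed annulus we get $\|h(\theta)\|\le c\,p^{n(r-1)}$, with $c$ independent of $h$ and $n$. Polynomials are dense among such functions, so $h\mapsto h(\theta)$ is multiplicative.

Let $P_{a,n}$ be the operator attached to the characteristic function of $a+p^n\ZZ_p$. On each closed annulus,
\begin{equation}\label{eq:proj}
\|(\theta-a)^jP_{a,n}\|\le c\,p^{n(r-1-j)}.
\end{equation}

\begin{lem}\label{lem:rankone}
If $E$ is irreducible and $H^1_{\dR}(\DD^*(\rho),\cEnd\,E)$ is finite-dimensional, then $r=1$.
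\end{lem}

\begin{proof}
Write $\ct$ for the constant term of a Laurent series. Choose global sections $v$ of $E$ and $w$ of $E^\vee$ with $\ct\langle v,w\rangle=1$. Each $P_{a,n}$ is a sum of $p$ operators $P_{a',n+1}$. By the ultrametric inequality, there is $a\in\ZZ_p$ with $|\ct\langle P_{a,n}v,w\rangle|\ge1$ for all $n$. Put
\[
h_n:=P_{a,n}v\otimes P_{-a,n}w\in\Gamma(\DD^*(\rho),\cEnd\,E).
\]
The adjoint of $\theta$ for the pairing $\ct\langle\cdot,\cdot\rangle$ is $-\theta$. Hence $|\ct(\operatorname{tr}h_n)|=|\ct\langle P_{a,n}v,w\rangle|\ge1$. On the other hand, \eqref{eq:proj} and the Leibniz rule give $\|\theta^{2r}h_n\|=O(p^{-2n})$ on each closed annulus.

Consider $\theta$ on the Fr\'echet space of traceless endomorphisms. It is injective by Schur's lemma, and its cokernel is finite-dimensional. By the open mapping theorem it is a closed embedding. So the traceless part of $h_n$ tends to zero, whereas the trace has norm at least $1$ at every radius. Thus $h_n$ is invertible over $F_{\rho'}$, for fixed $\rho'<\rho$ and large $n$. But $h_n$ has rank at most one.
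\end{proof}

The next lemma is Christol's transfer theorem, cf.\ \cite[\S13.7]{Ked10}. We deduce it from \eqref{eq:proj}.

\begin{lem}\label{lem:transfer}
If $E$ is Fuchsian near $0$ and the differences of its exponents are non-Liouville, then $E$ is Fuchsian on $\DD^*(\rho)$.
\end{lem}

\begin{proof}
Choose a Fuchsian basis near $0$ such that no two eigenvalues of $A$ differ by a nonzero integer. The eigenvalues lie in $\ZZ_p$, because $E$ is Robba. The basis extends $E$ to a vector bundle on $\DD(\rho)$. Let $v$ be a global section of this bundle, and let $\lambda$ be an eigenvalue.

Near $0$, expand $v$ into terms $x^lh$, with $l\geq0$ and $h$ a generalised eigenvector of $A$ for some eigenvalue $\mu$. The operator $P_{\lambda,n}$ keeps exactly the terms with $\mu+l\equiv\lambda\bmod p^n$. So $(P_{\lambda,n}-P_{\lambda,n+1})v$ vanishes at $0$ to some order $m_n$, and the non-Liouville condition gives $m_n/n\to\infty$. By \eqref{eq:proj} and the Schwarz lemma, $P_{\lambda,n}v$ converges on all of $\DD(\rho)$.

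Near $0$, the limit is the constant section given by the $\lambda$-component of $v(0)$. Hence the Fuchsian basis extends to $\DD^*(\rho)$. It remains a basis there, since horizontal maps have constant rank.
\end{proof}

\subsection{Eigenvectors in families}

\begin{lem}\label{lem:family}
Let $T$ be a smooth $k$-affinoid, and let $E$ be a connection of rank $r$ on $T\times\DD^*(\rho)^m$. Suppose that, for each $i$ and all radii $\rho_j\in p^\QQ$ less than $\rho$, the following holds at each Shilov point $\eta$ of $T\times\prod_{j\ne i}\{|x_j|=\rho_j\}$. The restriction of $E$ to the $x_i$-disc over $\eta$ becomes Fuchsian, with exponents in $\overline k$, over some complete extension of the residue field of $\eta$.

Then $E=H\otimes_{\cO(T)}\cO$ for a finite projective $\cO(T)$-module $H$. This module is stable under the vector fields of $T$ and under the $\theta_i$. The eigenvalues of the $\theta_i$ on $H$ lie in $\cR$ and represent conjugates of the given exponents.
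\end{lem}

\begin{proof}
First work over $T\times I$, where $I$ is a closed polyannulus. The norm on $E(T\times I)$ is equivalent to the maximum of the norms at the finitely many Shilov points. For each $i$, each of them lies on one of the $x_i$-discs in the statement. Let $\Xi\subset\cR$ be the finite set representing the exponents on these discs and their Galois conjugates.

Put $\Delta_n:=\{|z|\le p^{-n}\}$. The set $\Xi+\ZZ_p+\Delta_n$ is a finite union of closed discs, so polynomials are dense in its ring of analytic functions. Choose $\Pi_n\in k[z]$ within $p^{-rn}$ of the characteristic function of $\Xi+\Delta_n$ on this set. Let $A$ be an $r\times r$ matrix with eigenvalues in $\Xi$. By the Cauchy estimates, the matrices $\Pi_n(A+l)$ are bounded uniformly in $n$ and $l\in\ZZ$. As $n\to\infty$ they tend to $1$ for $l=0$, and to $0$ otherwise.

Checking at the Shilov points, we conclude that $\pi_i:=\lim_n\Pi_n(\theta_i)$ exists pointwise on $E(T\times I)$. In the same way we find
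\[
\prod_{\lambda\in\Xi}(\theta_i-\lambda)^r\,\pi_i=0,\qquad v=\sum_{l\in\ZZ}x_i^l\,\pi_i(x_i^{-l}v).
\]
The $\pi_i$ are continuous by Banach--Steinhaus, and they commute. Let $H$ be the image of $\pi:=\pi_1\cdots\pi_m$. For $h\in H$ and $a\in\cO(T\times I)$, we have
\begin{equation}\label{eq:ct}
\pi(ah)=\ct(a)\,h .
\end{equation}

The module $H$ generates a dense submodule of $E(T\times I)$. Submodules are closed, so finitely many elements of $H$ generate $E(T\times I)$. By \eqref{eq:ct}, they generate $H$ over $\cO(T)$. As $H$ is stable under the vector fields of $T$, it is projective. The surjection $H\otimes\cO(T\times I)\to E(T\times I)$ is injective, because the maps $v\mapsto\pi(x^{-l}v)$ recover the Laurent coefficients.

Finally, $H$ consists of all sections which are killed, for each $i$, by a polynomial in $\theta_i$ with roots in $\cR$. So it is independent of $I$, and the lemma follows by enlarging $I$.
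\end{proof}

\subsection{Proof of Theorem~\ref{thm:mon}}\label{sec:proofmon}

By \eqref{eq:coh}, the operator $\theta$ has finite-dimensional kernel and cokernel on $\Gamma(\DD^*(\rho),\cEnd\,E)$ for small $\rho$. So it has a continuous inverse up to operators of finite rank, and this persists after extending scalars to $\Omega$. As $H^0_{\dR}$ is always finite-dimensional, every subquotient of $\cEnd\,E_\Omega$ has finite-dimensional $H^1_{\dR}$.

By Proposition~\ref{prop:bound} and Lemmas~\ref{lem:twist} and~\ref{lem:rankone}, on a small punctured disc $E_\Omega$ is an iterated extension of connections of rank one. Their underlying line bundles are trivial, since $\Omega$ is spherically complete. Each is therefore given by an operator $\theta+h$. By (D1) the function $h$ is bounded, so it is holomorphic at $0$. On a smaller disc the connection is then isomorphic to $x^{h(0)}$.

Thus $\theta$ acts on $E_\Omega$ by a triangular matrix with constant diagonal entries $\lambda_1,\dots,\lambda_r\in\Omega$. We may assume that no two of them differ by a nonzero integer. Each operator $\theta+\lambda_i-\lambda_j$ on $\cO(\DD^*(\rho))$ has finite-dimensional cokernel, hence closed image. The image contains all $x^l$ with $l\neq0$, so it contains every function without constant term. Successive unipotent changes of basis therefore make the whole matrix constant. So $E_\Omega$ is Fuchsian.

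The set of eigenvalues of $\theta$ on the sections of $E_\Omega$ is $\{\lambda_i\}+\ZZ$. It is countable, and it is stable under the isometric $k$-automorphisms of $\Omega$. We claim that every $\lambda\in\Omega\setminus\overline k$ has an uncountable orbit. If $\lambda\in C$, its Galois orbit is infinite by the Ax--Sen--Tate theorem, hence uncountable. If $\lambda\notin C$, then $\lambda\mapsto\lambda+a$ defines an isometric automorphism of $C(\lambda)$ for all small $a\in C$. In both cases the automorphisms extend to $\Omega$, by Kaplansky's uniqueness theorem for maximal immediate extensions.

So all $\lambda_i$ lie in $\overline k$. Now apply Lemma~\ref{lem:family}, with $T$ a point and $m=1$.\qed

\section{The Riemann--Hilbert correspondence}

\subsection{Connections}

Let $S$ be a variety. Fix a smooth compactification $\overline S$ with strict normal crossings boundary $D$.

\begin{prop}\label{prop:reg}
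A connection $E$ on $S$ is regular if and only if $\LL(E^{\an})$ is uniform.
\end{prop}

\begin{proof}
A regular connection has a logarithmic extension to $\overline S$ \cite{Del70}, so Lemma~\ref{lem:log} applies.

For the converse, we may pull back to a curve and work near a point at infinity. Choose a cyclic vector over the field of meromorphic germs, with operator $\theta^r+a_1\theta^{r-1}+\dots+a_r$. By Proposition~\ref{prop:bound} and (D1), the Gauss norms $|a_i|_\rho$ stay bounded as $\rho\to0$. So the $a_i$ are holomorphic, which is Fuchs's criterion for regularity.
\end{proof}

\begin{defn}\label{defn:tame}
A \emph{test disc} is a morphism $c\colon\DD_K^*\to S^{\an}$, over an extension $K/k$, which extends to $\DD_K\to\overline S^{\an}$. A lisse sheaf $\LL$ on $S^{\an}$ is \emph{tame} if it is uniform and, for every test disc,
\[
\dim_KH^1\big(\DD^*_K(\rho)_{\proet},\cEnd\,c^*\LL\big)<\infty\quad\text{for all small }\rho .
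\]
By Theorem~\ref{thm:mon}, each $c^*\LL$ then has exponents. We say that $\LL$ has \emph{exponents in $\Sigma$} if they all lie in $\Sigma$.
\end{defn}

This does not depend on $\overline S$, by the valuative criterion of properness.

\begin{thm}\label{thm:deligne}
The functor $E\mapsto\LL(E^{\an})$ is an equivalence between regular connections on $S$ with exponents in $\Sigma$ and tame sheaves on $S^{\an}$ with exponents in $\Sigma$.
\end{thm}

\begin{proof}
Let $E$ be regular with exponents in $\Sigma$. Then $\LL(E^{\an})$ is uniform by Proposition~\ref{prop:reg}. On a test disc, a logarithmic extension of $E$ pulls back to a logarithmic connection. Its residue is an integral combination of commuting residues along $D$, so it has eigenvalues in $\Sigma$. After shearing, (D6) shows that $c^*E$ is Fuchsian near $0$. For non-Liouville $\lambda$, the operator $\theta+\lambda$ on $\cO(\DD_K^*(\rho))$ has cokernel of dimension at most one. Hence $\LL(E^{\an})$ is tame with exponents in $\Sigma$. Full faithfulness follows from Theorem~\ref{thm:sol}(iii).

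Conversely, let $\LL$ be tame of rank $r$ with exponents in $\Sigma$, defined over $\BB^q$. By Corollary~\ref{cor:lisse}, $\LL=\LL(E)$ for a connection $E$ on $S^{\an}$. We extend $E$ to $\overline S^{\an}$.

\emph{Step 1: local extensions.} By \cite[Theorem 1.18]{Kie67}, $D^{\an}$ is covered by open subsets $T\times\DD^m$ of $\overline S^{\an}$, with $T$ a smooth affinoid and $D=\{x_1\cdots x_m=0\}$. Let $\eta$ be a Shilov point as in Lemma~\ref{lem:family}. Its completed residue field is discretely valued, so it embeds in an extension $K/k$. The $x_i$-disc over $\eta$ thus gives a test disc, and we apply \S\ref{sec:local} over $K$.

On this disc, $E$ is Fuchsian near $0$ with exponents in $\Sigma$. By Proposition~\ref{prop:bound} and Lemma~\ref{lem:twist}, $E_\Omega$ is a sum of connections $x^\mu\otimes E_\mu$ on $\DD^*(\rho_0)$, with $E_\mu$ Robba. Here $\rho_0$ depends only on $q$ and $r$. Each $E_\mu$ is Fuchsian near $0$, and the differences of its exponents lie in $\Sigma$. By Lemma~\ref{lem:transfer}, $E_\Omega$ is Fuchsian on all of $\DD^*(\rho_0)$.

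As $\rho_0$ is independent of $\eta$, Lemma~\ref{lem:family} applies. It extends $E$ to a logarithmic connection $H\otimes\cO$ on $T\times\DD(\rho_0)^m$, whose residues have eigenvalues in $\cR\cap\Sigma$.

\emph{Step 2: gluing.} Consider two such extensions on an overlap. Outside $D$, the identity of $E$ is a horizontal isomorphism between them. Restrict it to a disc which meets $D$ transversally at a classical smooth point. By (D6), both extensions have holomorphic Fuchsian bases near the centre. The isomorphism is constant in these bases, because no two elements of $\cR$ differ by a nonzero integer.

So the polar Laurent coefficients of the isomorphism along $D$ vanish at all classical points, and hence vanish. The same holds for its inverse. The local extensions therefore glue to a logarithmic connection on $\overline S^{\an}$. It is algebraic by GAGA, and its restriction to $S$ is regular with exponents in $\Sigma$.
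\end{proof}

\subsection{Regular holonomic complexes}

\begin{defn}
The category $D_{\mathrm c,\Sigma}(X,\BB)$ is the full subcategory of $D^b(X^{\an}_{\proet},\BB)$ consisting of the complexes $F$ for which there is a stratification with the following property. For all $i$ and all strata $\iota\colon S\to X$, the sheaf $\cH^i(F)_S$ is lisse along $S$, and $\iota^*\cH^i(F)$ is tame with exponents in $\Sigma$.
\end{defn}

\begin{thm}\label{thm:RH}
The functor $\Sol\colon D_{\mathrm{rh},\Sigma}(X)^{\mathrm{op}}\to D_{\mathrm c,\Sigma}(X,\BB)$ is an equivalence.
\end{thm}

\begin{proof}
Let $E\in D_\Sigma(S)$ be a connection on a stratum $\iota\colon S\to X$ of codimension $c$. By \S\ref{sec:proofsol}, the sheaf $G(E):=\Sol(\iota_+E[-c])$ is lisse along $S$. Theorem~\ref{thm:sol}(ii) gives
\begin{equation}\label{eq:G}
\iota^*G(E)=\Sol(\iota^*\iota_+E[-c])=\LL(E^{\vee,\an}).
\end{equation}
For $M\in D_{\mathrm{rh},\Sigma}(X)$, the connections $\cH^{-i}(\iota^*M)$ are regular. By \eqref{eq:strat}, \eqref{eq:G} and Theorem~\ref{thm:deligne}, $\Sol(M)$ lies in $D_{\mathrm c,\Sigma}(X,\BB)$.

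The functor is fully faithful by Theorem~\ref{thm:sol}(iii). Its essential image is therefore a triangulated subcategory of $D^b(X^{\an}_{\proet},\BB)$. Every $F\in D_{\mathrm c,\Sigma}(X,\BB)$ is an iterated extension of shifts of the sheaves $G=\cH^i(F)_S$, so it suffices to show that these lie in the image.

By Theorem~\ref{thm:deligne}, we have $\iota^*G\cong\LL(E^{\vee,\an})$ for a regular connection $E$ on $S$ with exponents in $\Sigma$. By \eqref{eq:G} and Lemma~\ref{lem:strata}, it follows that $G\cong G(E)$. This is the solution complex of $\iota_+E[-c]\in D_{\mathrm{rh},\Sigma}(X)$.
\end{proof}

\begin{thebibliography}{DLLZ23}

\bibitem[And04]{And04} Y. Andr\'e, \emph{Comparison theorem between algebraic and analytic de Rham cohomology (with emphasis on the $p$-adic case)}, J. Th\'eor. Nombres Bordeaux 16 (2004).

\bibitem[AB01]{AB01} Y. Andr\'e and F. Baldassarri, \emph{De Rham cohomology of differential modules on algebraic varieties}, Progr. Math. 189, Birkh\"auser, 2001.

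\bibitem[BB21]{BB21} T. Bitoun and A. Bode, \emph{Extending meromorphic connections to coadmissible D-cap-modules}, J. Reine Angew. Math. 778 (2021).

\bibitem[CM97]{CM97} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. 146 (1997).

\bibitem[Cla66]{Cla66} D. Clark, \emph{A note on the $p$-adic convergence of solutions of linear differential equations}, Proc. Amer. Math. Soc. 17 (1966).

\bibitem[DK16]{DK16} A. D'Agnolo and M. Kashiwara, \emph{Riemann--Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES 123 (2016).

\bibitem[Del70]{Del70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[DLLZ23]{DLLZ23} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

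\bibitem[Dwo97]{Dwo97} B. Dwork, \emph{On exponents of $p$-adic differential modules}, J. Reine Angew. Math. 484 (1997).

\bibitem[GW26]{GW26} H. Gao and Y. Wang, \emph{Galois representations over convergent de Rham period ring}, arXiv:2604.21605.

\bibitem[Kas75]{Kas75} M. Kashiwara, \emph{On the maximally overdetermined system of linear differential equations I}, Publ. RIMS 10 (1975).

\bibitem[Kas84]{Kas84} M. Kashiwara, \emph{The Riemann--Hilbert problem for holonomic systems}, Publ. RIMS 20 (1984).

\bibitem[Ked07]{Ked07} K. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I}, Compos. Math. 143 (2007).

\bibitem[Ked10]{Ked10} K. Kedlaya, \emph{$p$-adic differential equations}, Cambridge University Press, 2010.

\bibitem[Ked15]{Ked15} K. Kedlaya, \emph{Local and global structure of connections on nonarchimedean curves}, Compos. Math. 151 (2015).

\bibitem[Ked21]{Ked21} K. Kedlaya, \emph{Good formal structures for flat meromorphic connections II, III}, J. Amer. Math. Soc. 24 (2011); Publ. RIMS 57 (2021).

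\bibitem[Kie67]{Kie67} R. Kiehl, \emph{Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper}, Publ. Math. IH\'ES 33 (1967).

\bibitem[LM88]{LM88} Y. Laurent and T. Monteiro Fernandes, \emph{Syst\`emes diff\'erentiels fuchsiens le long d'une sous-vari\'et\'e}, Publ. RIMS 24 (1988).

\bibitem[LZ17]{LZ17} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[Meb84]{Meb84} Z. Mebkhout, \emph{Une \'equivalence de cat\'egories} and \emph{Une autre \'equivalence de cat\'egories}, Compos. Math. 51 (1984).

\bibitem[MS89]{MS89} Z. Mebkhout and C. Sabbah, \emph{$\cD$-modules et cycles \'evanescents}, in: Z. Mebkhout, \emph{Le formalisme des six op\'erations de Grothendieck pour les $\cD_X$-modules coh\'erents}, Hermann, 1989.

\bibitem[Moc11]{Moc11} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

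\bibitem[Sch13]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013); corrigendum, 4 (2016).

\bibitem[SW20]{SW20} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.

\bibitem[Tat67]{Tat67} J. Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields, Springer, 1967.

\bibitem[Wie23]{Wie23} F. Wiersig, \emph{Galois and pro-\'etale cohomology of overconvergent de Rham period rings}, arXiv:2309.13769.

\bibitem[Wie25]{Wie25} F. Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert functor for coadmissible D-cap-modules}, arXiv:2506.12601.

\bibitem[Wie26a]{Wie26a} F. Wiersig, \emph{The $p$-adic Cauchy theorem and overconvergent period sheaves}, arXiv:2606.11707.

\bibitem[Wie26b]{Wie26b} F. Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert functor for filtered coherent $\cD$-modules}, arXiv:2609.24123.

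\end{thebibliography}

\end{document}
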